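\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\bA{\mathbb{A}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cV{\mathcal{V}}
\newcommand\frt{\mathfrak{t}}
\newcommand\vG{G^{\vee}}
\newcommand\vB{B^{\vee}}
\newcommand\vN{N^{\vee}}
\newcommand\vT{T^{\vee}}
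\newcommand\tU{\widetilde{\mathcal{U}}}
\newcommand\Bun{\mathrm{Bun}}
\newcommand\Loc{\mathrm{Loc}}
\newcommand\Conn{\mathrm{Conn}}
\newcommand\QC{\mathrm{QCoh}}
\newcommand\Perf{\mathrm{Perf}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\IW{\mathrm{IW}}
\newcommand\CT{\mathrm{CT}}
\newcommand\dR{\mathrm{dR}}
\newcommand\ad{\mathrm{ad}}
\newcommand\pr{\mathrm{pr}}
\newcommand\dep{\mathrm{dep}}
\newcommand\ssupp{\mathit{ss}}
\newcommand\RG{R\Gamma}
\newcommand\ot{\otimes}
\newcommand\sss{\subsubsection}

\title{Tempered Geometric Langlands with Iwahori level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the tempered geometric Langlands equivalence with Iwahori level structure, in its de Rham and Betti forms, for every semisimple group and every marked curve of genus at least two. We deduce it from the unramified equivalence by adding marked points, in the manner of the Taylor--Wiles method.
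\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nadler and Yun \cite{NY-glue} proposed to approach the Betti geometric Langlands conjecture \cite{BN} by degenerating a curve and gluing the categories attached to its marked pieces. The conjecture for unmarked curves has since been proved by another route, in both its de Rham and Betti forms \cite{GLC}. For marked curves and non-abelian groups it has, to our knowledge, remained open outside a few cases in genus zero. Here we go in the direction opposite to gluing: we start from the unramified theorem and deduce the tempered equivalence for marked curves.

\subsection{Statement of the main result}

We work over $\CC$, and all categories and functors are derived. Let $G$ be a connected semisimple group with Borel subgroup $B=TN$, and let $\vG\supset\vB=\vT\vN$ be the dual groups. Let $X$ be a smooth connected projective curve of genus $g\ge2$, let $S\subset X$ be finite, and set $U=X\setminus S$.

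On the automorphic side, let $\Bun_S$ be the stack of $G$-bundles on $X$ with $B$-reductions, or \emph{flags}, along $S$. Let $\cD_S$ be its category of D-modules. Let $\cA_S$ be the category of \emph{nilpotent sheaves}: sheaves in the classical topology, with no finiteness condition, whose singular support lies in the global nilpotent cone $\cN\subset T^*\Bun_S$.

On the spectral side, let $\Conn_S$ be the stack of $\vG$-bundles on $X$ with flags along $S$ and a logarithmic connection whose residues lie in $\mathrm{Lie}(\vN)$. Its Betti counterpart is
\[
\Loc_S=\Loc_{\vG}(U)\times_{(\vG/\vG)^S}(\vN/\vB)^S .
\]
Hecke modifications give actions $\star$ of $\QC(\Conn_S)$ on $\cD_S$ and of $\QC(\Loc_S)$ on $\cA_S$ (see \S\ref{ss:action}). Let $P_S\in\cD_S$ be the Whittaker sheaf, and $W_S\in\cA_S$ its nilpotent projection (see \S\ref{ss:whit} and \S\ref{ss:alg}).

\begin{defn}\label{d:temp}
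Fix $s\in S$. An object of $\cD_S$ or $\cA_S$ is \emph{anti-tempered} if all of its Hecke translates at $s$ are killed by Iwahori--Whittaker averaging at $s$. The \emph{tempered} subcategory is the left orthogonal to the anti-tempered objects.
\end{defn}

This is the Iwahori form of the notion introduced in \cite{AG}; compare \cite{FR}, \cite{Nam}, \cite{Tay}.

\begin{theorem}[See Theorems \ref{th:betti}, \ref{th:image} and \ref{th:dR}]\label{th:main}
For every nonempty $S$, acting on the Whittaker sheaf gives equivalences
\[
\Phi^{\dR}:\QC(\Conn_S)\xrightarrow{\ \sim\ }\cD_S^{\mathrm{temp}},
\qquad
\Phi:\QC(\Loc_S)\xrightarrow{\ \sim\ }\cA_S^{\mathrm{temp}} .
\]
\end{theorem}

The center of $G$ is arbitrary, and reducible local systems are included. Both functors are linear over the spectral side, so we may take fibers.

\begin{cor}
For every $\CC$-point of $\Conn_S$, the category $\mathrm{Vect}\ot_{\QC(\Conn_S)}\cD_S^{\mathrm{temp}}$ of tempered Hecke eigensheaves with that eigenvalue is equivalent to $\mathrm{Vect}$.
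\end{cor}

The main point is full faithfulness. As in \cite[IV, V]{GLC}, this is the assertion that an algebra $\cE_S\in\QC(\Loc_S)$, the relative endomorphism algebra of $W_S$, is the structure sheaf. The proof has the following steps.
\begin{itemize}
\item The algebra $\cE_S$ is connective (\S\ref{s:setup}). If we add a marked point and restrict to local systems unramified there, its local invariants do not change (\S\ref{s:level}).
\item Suitable Schur functors of integrated Hecke functors send all constructible sheaves to nilpotent sheaves. It follows that $\cE_S$ has depth bounded below at each point (\S\ref{s:av}).
\item Near a local system with Zariski dense monodromy, $\cE_S$ is a vector bundle. Every component of $\Loc_S$ contains an unramified such point, so the rank is one (\S\ref{s:dense}).
\item The cone of $\cO\to\cE_S$ is therefore supported on the non-dense locus. As points are added, the codimension of this locus grows without bound, while the depth estimate at a given local system stays fixed. This forces the cone to vanish (\S\ref{s:patch}).
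\item A microlocal argument identifies the essential image (\S\ref{s:image}). The Riemann--Hilbert correspondence then gives the de Rham statement (\S\ref{s:dR}).
\end{itemize}
In particular, we never compute the Langlands transform of an Eisenstein series.

\subsection{Earlier work}

The Betti equivalence is known for $\mathbb{P}^1$ with two marked points, by Dhillon and Taylor \cite{DT}, and for $\mathrm{SL}_2$ and $\mathrm{PGL}_2$ on $\mathbb{P}^1$ with three marked points \cite{NY-pants}. In the de Rham setting, F\ae rgeman \cite{Fae} studied the tame spectral action and the existence of eigensheaves for irreducible connections. Nam \cite{Nam} describes the Iwahori Langlands functor, and proves the local equivalences that begin an approach modeled on \cite{GLC}. Tame eigensheaves for $\mathrm{SL}_n$ in positive characteristic are constructed in \cite{OAI}.

We borrow several ideas. Auxiliary points, and the comparison of depth with dimension, come from Taylor--Wiles \cite{TW} and Calegari--Geraghty \cite{CG}. The functors of \S\ref{s:av} generalize the averaging functors of \cite{FGV2}. The comparison of $!$ and $*$ Poincar\'e series in \S\ref{s:dense} follows \cite[IV]{GLC}, and Lemma \ref{l:cusp} is a sheaf version of the cuspidality of Hecke-finite functions \cite{Laf}. The strategy of \S\ref{s:image} is that of F\ae rgeman--Raskin \cite{FR}. The strategy of \S\ref{s:dR} is that of \cite{AGKRRV} and \cite[I]{GLC}.

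\subsection{Further directions}

The full conjecture describes all of $\cD_S$ and $\cA_S$ by ind-coherent sheaves with nilpotent singular support. We prove only its tempered part. In the unramified case the full statement is deduced from the tempered one using Eisenstein series \cite[I]{GLC}. We also do not treat genus at most one, non-unipotent local monodromy, or the gluing conjecture of \cite{NY-glue} itself.

\section{Spectral actions and Whittaker sheaves}\label{s:setup}

This section fixes notation, states the results we take from the literature, and introduces the algebra $\cE_S$. We allow $S$ to be empty unless stated otherwise.

\subsection{Spectral stacks}

\sss{Notation}
Fix $x\in U$. Points added to $S$ will always be different from $x$. Let $\cB=\vG/\vB$, and let $\tU=\vG\times^{\vB}\vN$ be the Springer resolution. Then $\Loc_S=R_S/\vG$, where $R_S\subset(\vG)^{2g}\times\tU^S$ is cut out by $\prod[a_i,b_i]\prod u_s=1$. Set
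\[
d_S=(2g-1)\dim G+2|S|\dim N .
\]
We use the same symbol for a complex on $\Loc_S$ and its pullback to $R_S$.

A representation $V$ of $\vG$ gives a universal local system $\cV$ on $U$, with fiber $\cV_x$ at $x$ and value $V_\sigma$ at a local system $\sigma$. A tuple $\lambda$ of weights indexed by $S$ gives a line bundle $\cO(\lambda)$, ample on $R_S$ when $\lambda$ is strictly dominant. Since $R_S$ is projective over an affine scheme, the bundles $\cV_x\ot\cO(\lambda)$ generate $\QC(\Loc_S)$.

We call a point of $R_S$ \emph{dense} if its monodromy group is Zariski dense in $\vG$, and \emph{unramified} if $u_s=1$ for all $s$.

\begin{lemma}\label{l:geom}
\begin{enumerate}
\item $R_S$ is a classical local complete intersection of pure dimension $d_S$.
\item Each irreducible component of $R_S$ contains a dense unramified point.
\item A closed subset of $R_S$ with no dense point has dimension at most $d_S-|S|+2\dim G$.
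\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the simply connected cover of $\vG$. By Frobenius's formula, a fiber of the product of commutators $H^{2g}\to H$ has $|H(\mathbb{F}_q)|^{2g-1}(1+\epsilon)$ points over $\mathbb{F}_q$, where $|\epsilon|\le\sum_{\chi\ne1}\chi(1)^{2-2g}$. This sum tends to $0$ as $q\to\infty$ \cite[Theorem 1.1]{LS}. By the Lang--Weil estimate, each geometric fiber has the expected dimension and only one component of that dimension, so it is irreducible. The same follows in characteristic zero, and the map is flat.

Hence, for $\zeta\in\pi_1(\vG)$, the subscheme $\{\prod[a_i,b_i]\prod u_s=\zeta\}$ of $H^{2g}\times\tU^S$ is irreducible of dimension $d_S$. The union of these is a finite \'etale cover of $R_S$, which proves (1). For (2), choose $a_1,b_1$ generating a dense subgroup, and use that every element of $H$ is a commutator \cite{Ree}.

A proper closed subgroup of $\vG$ is reductive or lies in a proper parabolic subgroup. It is thus conjugate into one of countably many proper closed subgroups $H'$. No $H'$ contains all unipotent elements. So the points with monodromy conjugate into $H'$ form a constructible set of dimension at most $(2g+1)\dim G+|S|(\dim\tU-1)$. Since $\CC$ is uncountable, (3) follows.
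\end{proof}

\sss{Types}\label{sss:types}
Fix irreducible representations $V_1,\dots,V_r$ whose highest weights generate the character lattice of $\vT$. The \emph{type} of $\sigma$ is the tuple $\frt$ of semisimplifications of the $V_{j,\sigma}$. Let $\Loc_\frt\subset\Loc_S$ and $\Conn_\frt\subset\Conn_S$ be the closed loci of type $\frt$. (Both are supports of perfect complexes, by Lemma \ref{l:exist} and \S\ref{sss:dRsymbol}.)

The framed versions of $\Loc_S$ and $\Conn_S$ are analytically isomorphic, so $\Conn_S$ is also classical. This isomorphism is algebraic on the formal completions along $\Loc_\frt$ and $\Conn_\frt$. Indeed, over an infinitesimal neighborhood of $\Loc_\frt$, the algebra $\CC[\pi_1(U)]$ acts on each $\cV_x$ through a finite-dimensional quotient. Deligne's canonical extension, an exact tensor functor, therefore applies to $\cV$ and defines the map. We also see that, over such a neighborhood, $\cV$ is a finite extension of external products of coherent sheaves with local systems on $U$.

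\subsection{Spectral actions}\label{ss:action}

Write $H_V(F)$ for the Hecke transform of $F$ on $\Bun_S\times U$, and $H_{V,x}(F)$ for its restriction to $x$.

\begin{theorem}[{\cite[\S6.3]{NY-spec}; \cite[\S1.3]{Fae}, \cite{Nam}}]\label{th:action}
The Hecke functors give actions of $\QC(\Loc_S)$ on $\cA_S$ and of $\QC(\Conn_S)$ on $\cD_S$. In both cases:
\begin{enumerate}
\item $H_V(F)\simeq\cV\star F$, and likewise over $U^n$, compatibly with fusion and permutations.
\item At $s\in S$, the category $\QC(\vN/\vB)$ acts through the functor of \cite{AB}. Thus $V\ot\cO$ acts by the central sheaf $Z_V$, and $\cO(\lambda)$ acts by a Wakimoto sheaf, which is costandard for dominant $\lambda$.
\item Nearby cycles at $s$ match the identifications in (1) and (2).
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{Fae} the de Rham action is deduced from a factorizable Satake functor with tame ramification, quoted there from forthcoming work. We need only nilpotent residues. In that case the functor is the restriction to the diagonal of Nam's factorizable Bezrukavnikov equivalence \cite{Nam}, which is local at each marked point. The de Rham action is needed to state Theorem \ref{th:main}. It also enters our Betti argument, through Proposition \ref{p:key}.
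\end{remark}

\sss{Testing on closed points}\label{sss:k0}
Choose a countable algebraically closed field $k_0\subset\CC$ over which $X$ and $S$ are defined. The actions and the Whittaker sheaves come from $k_0$ by extension of scalars; here $k_0$ is the coefficient field in the Betti case and the ground field in the de Rham case. Every point of a $k_0$-scheme of finite type is the image of a $\CC$-point, and the residue fields generate its derived category \cite{Nee}. So an object defined over $k_0$, in a module category over either spectral stack, vanishes if it is killed by the skyscraper sheaves at all $\CC$-points.

\subsection{Whittaker sheaves}\label{ss:whit}

\sss{The sheaf $P_S$}
Let $\rho$ be half the sum of the positive coroots, and fix a square root of the canonical bundle $\omega$. As usual, we identify $G$-bundles with torsors for the twist of $G$ by $\rho(\omega)$. Let $G'\supset N'$ be the twists of $G\supset N$ by the $T_{\ad}$-bundle $\rho(\omega(S))$. The two twists of $G$ agree over $U$, and all Iwahori subgroups of the loop group at $s$ are conjugate. We may therefore identify $\Bun_S$ with the stack of $G'$-torsors with flags along $S$.

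Let $Y$ classify $N'$-torsors together with flags along $S$ opposite to the $N'$-reduction. It is the quotient of an affine space by a unipotent group. Its points are torsors for a group scheme whose simple root bundles are all $\omega$. We obtain maps
\[
\Bun_S\xleftarrow{\ p\ }Y\longrightarrow\prod_{\alpha\text{ simple}}H^1(X,\omega)\xrightarrow{\ \mathrm{sum}\ }\bA^1 .
\]
Let $e$ be the pullback of the exponential D-module, and set $P_S=p_!e$. This is a compact object of $\cD_S$.

The map $p$ factors through $Y/\Gm$, where $\Gm$ acts by $2\rho$. The pushforward of the exponential to $\bA^1/\Gm$ is regular, so $P_S$ is regular holonomic. We also regard $P_S$ as a constructible sheaf.

\sss{Local Whittaker categories}
Let $J\subset G'(\cO_s)$ be the preimage of $N$, with its generic character $\psi$. Let $\IW(\Fl)$ and $\IW(\Gr)$ be the bounded holonomic $(J,\psi)$-equivariant categories on the affine flag variety and affine Grassmannian of $G$. Poincar\'e series gives a functor $\IW(\Fl)^{\ot S}\to\cD_S$ commuting with convolution. It sends $\delta_0^{\boxtimes S}$ to $P_S$, where $\delta_0$ is the clean object on a minimal orbit.

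By \cite{AB}, acting on $\delta_0$ is an equivalence
\begin{equation}\label{eq:AB}
\Perf(\vN/\vB)\simeq\IW(\Fl).
\end{equation}
With our choice of $J$, this is their theorem when $G$ is adjoint. In general $\Fl$ is a union of components of $\Fl_{G_{\ad}}$, and $\delta_0$ is a length zero translate of the adjoint generator. Such a translate corresponds to a line bundle, so \eqref{eq:AB} follows.

Let $\delta_1$ correspond to $\cO(-\rho)$ in the adjoint normalization. It is a line bundle twist of $\delta_0$, so its Poincar\'e series $Q_S$ is a line bundle twist of $P_S$. Write $q:\Fl\to\Gr$ for the projection. For dominant $\lambda$, the object $\cO(-\lambda)\star\delta_1$ is standard, and its pushforward by $q$ is a shift of the standard object indexed by $\lambda+\rho$. The Casselman--Shalika formula \cite{BGMRR} says that $q_!\delta_1$ freely generates $\IW(\Gr)$ over $\mathrm{Rep}(\vG)$, and that these standard objects correspond to the irreducible representations.

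Let $\cO_0\in\Perf(\vN/\vB)$ be the structure sheaf of $\{1\}/\vB$.

\begin{lemma}\label{l:local}
\begin{enumerate}
\item For a constructible Hecke kernel $h$ at $s\in S$, we have $h\star P_S\simeq\cG\star P_S$ for some $\cG\in\Perf(\vN/\vB)$.
\item Let $S'=S\sqcup\{y\}$, and let $q:\Bun_{S'}\to\Bun_S$ be the projection. After normalizing shifts,
\[
q_!Q_{S'}\simeq Q_S,\qquad q^!Q_S\simeq\cO_0\star Q_{S'} .
\]
Moreover $q_!(M^\vee\star Q_{S'})=0$ for every finite complex $M$ of $\vB$-modules with $\RG(\cB,M)=0$. Here $\cO_0$ and $M^\vee$ act at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:AB}. The first isomorphism in (2) holds because $q_!\delta_1$ is the spherical vacuum object.

Write $q^!q_!\delta_1=\cG\star\delta_1$. By adjunction and the Casselman--Shalika formula, $\RG(\tU,\cG(\lambda))$ is concentrated in one degree and has dimension $\dim V_\lambda$, for every dominant $\lambda$. By Serre vanishing, $\cG$ has a single cohomology sheaf. Its support is proper and $\vG$-stable, hence equal to the zero section. The Hilbert polynomial then shows that this sheaf is $\cO_0$, and the case $\lambda=0$ shows that it lies in degree $0$. This gives the second isomorphism.

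If $\RG(\cB,M)=0$, the same adjunction shows that $q_!(M^\vee\star\delta_1)$ is left orthogonal to all of $\IW(\Gr)$. So it is zero.
\end{proof}

\sss{Exactness}
The \emph{Kostant point} $\xi_S\in\cN$ is the Higgs field $\sum_\alpha f_\alpha$ on the trivial $G'$-torsor, where the $f_\alpha$ are the canonical negative simple root vectors. It is a smooth point of $\cN$, and its residues along $S$ are regular.

\begin{theorem}[\cite{NT}, \cite{Tay}]\label{th:exact}
\begin{enumerate}
\item After a shift of $P_S$, the functor $\Hom(P_S,-)$ on $\cA_S$ is the microstalk at $\xi_S$. It is continuous, is $t$-exact for the perverse $t$-structure, and commutes with Verdier duality.
\item A nilpotent sheaf is killed by Iwahori--Whittaker averaging at $s\in S$ if and only if no Higgs field in its singular support has regular residue at $s$.
\item For every $V$, the composition of $Z_V\star-$ with this averaging is $t$-exact.
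\end{enumerate}
\end{theorem}

Part (1) is the main theorem of \cite{NT}, in the tame form given at the end of that paper. Parts (2) and (3) are Theorem 1 and the third result of the introduction in \cite{Tay}. There, averaging is realized by convolution with the big tilting sheaf.

It suffices to know these statements for $G_{\ad}$, with $N$-reductions along $S$. The stack of $G$-bundles with $N$-reductions along a nonempty $S$ is finite \'etale over the adjoint one, and is a torus torsor over $\Bun_S$. Averaging and residues may be taken relative to any hyperspecial parahoric containing the Iwahori subgroup, and Definition \ref{d:temp} refers to all of these.

Suppose $S\neq\emptyset$. On $\cA_S$ we have $H_{V,x}\simeq Z_V\star-$, so the theorem implies:
\begin{equation}\label{eq:exact}
\Hom(P_S,H_{V,x}(-))\text{ is $t$-exact on }\cA_S .
\end{equation}

\subsection{The Whittaker algebra}\label{ss:alg}

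\sss{The projection}\label{sss:Pi}
The inclusion of $\cA_S$ into all sheaves preserves limits and colimits \cite[Appendix A]{NY-glue}. Let $\Pi$ be its left adjoint, and set $W_S=\Pi P_S$. This object is compact by Theorem \ref{th:exact}(1).

A functor commutes with $\Pi$ if it preserves both nilpotent sheaves and their left orthogonal. This holds whenever the functor and its right adjoint both preserve nilpotent sheaves. In particular it holds for Hecke functors at a point, and for $q_!$ and $q^!$. So Lemma \ref{l:local} remains true after applying $\Pi$.

\sss{Definition of $\cE_S$}
The functor $\Phi(\cG)=\cG\star W_S$ preserves compact objects. Its right adjoint $c$ is therefore continuous, and is $\QC(\Loc_S)$-linear by rigidity. Set
\[
\cE_S=c(W_S),\qquad \cI_S=\mathrm{Cone}(\cO\to\cE_S).
\]
Then $\cE_S$ is a unital algebra and $c\Phi(\cG)=\cG\ot\cE_S$. Thus $\Phi$ is fully faithful if and only if $\cI_S=0$. We have
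\begin{equation}\label{eq:E}
\RG(\Loc_S,\cG\ot\cE_S)=\Hom(P_S,\cG\star W_S).
\end{equation}
Twisting $W_S$ by a line bundle does not change $\cE_S$. We define $c^{\dR}$ and $\cE_S^{\dR}$ in the same way, starting from $\Phi^{\dR}(\cG)=\cG\star P_S$.

We use the unramified Betti equivalence only through the following consequence.

\begin{theorem}[{\cite[I, V]{GLC}}]\label{th:unram}
We have $\cI_\emptyset=0$.
\end{theorem}

\begin{prop}\label{p:conn}
For $S\ne\emptyset$, the complex $\cE_S$ lies in cohomological degrees $\le0$.
\end{prop}

\begin{proof}
The object $W_S$ corepresents a $t$-exact functor, so it lies in perverse degrees $\le0$. For dominant $\lambda$, the functor $\cO(\lambda)\star-$ is convolution with a costandard sheaf. It is right $t$-exact by Artin vanishing \cite[Proposition 10.3.17]{KS}.

By \eqref{eq:exact} and \eqref{eq:E}, every isotypic component of $\RG(R_S,\cE_S(\lambda))$ lies in degrees $\le0$. Sections over a standard affine open subset of $R_S$ are a filtered colimit of such complexes.
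\end{proof}

\section{Adding a marked point}\label{s:level}

In this section we compare $\cE_S$ with $\cE_{S'}$ along the locus where the additional monodromy is trivial.

\subsection{Local invariants}

\begin{defn}
A closed point $z\in R_S$ is \emph{good} if the derived fiber of $\cE_S$ at $z$ is $\CC$, in degree zero. We also set
\[
\dep(z)=\inf\{n: H^n_z(R_S,\cE_S)\neq0\}-d_S\ \in\ \mathbb{Z}\cup\{\pm\infty\}.
\]
\end{defn}

The fiber is a unital algebra, so $z$ is good exactly when the fiber of $\cI_S$ vanishes. It is equivalent to ask that the local cohomology $\RG_z(\cI_S)$ vanish, or that the derived completion of $\cE_S$ at $z$ be free of rank one.

We will use the following observation twice. If a function $f$ acts locally nilpotently on the cohomology of a complex $C$, then
\begin{equation}\label{eq:kos}
\inf\mathrm{Cone}(f:C\to C)=\inf C-1 .
\end{equation}
Here $\inf$ is the infimum of the degrees with nonzero cohomology.

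\subsection{Independence of the level}

\begin{prop}\label{p:level}
Let $S\subset S'$. Let $z'\in R_{S'}$ have trivial monodromy along $S'\setminus S$, and let $z\in R_S$ be obtained by forgetting the flags there. Then $\dep(z')=\dep(z)$, and $z'$ is good if and only if $z$ is good.
\end{prop}

\begin{proof}
We may assume $S'=S\sqcup\{y\}$. Let $L$ be defined like $\Loc_S$, but allowing arbitrary monodromy at $y$. Let $L_0=\Loc_{S'}\times_{\vN/\vB}\{1\}/\vB$. There are two factorizations of the same map,
\[
L_0\xrightarrow{\ i\ }\Loc_{S'}\longrightarrow L,\qquad
L_0\xrightarrow{\ \pi\ }\Loc_S\xrightarrow{\ j\ }L .
\]
Here $i$ is a regular embedding of codimension $\dim N$, $\pi$ is a $\cB$-bundle, and $j$ is a closed embedding.

The action of $\QC(L)$ is built from Hecke functors away from $y$, so $q_!$ and $q^!$ are linear over it. Write $\underline{\Hom}$ for Hom objects in $\QC(L)$. For a finite complex $M$ of $\vB$-modules, Lemma \ref{l:local}(2) gives
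\begin{align*}
j_*\pi_*(M\ot i^*\cE_{S'})&\simeq\underline{\Hom}(M^\vee\star\Pi Q_{S'},\,q^!\Pi Q_S)\\
&\simeq\underline{\Hom}(q_!(M^\vee\star\Pi Q_{S'}),\,\Pi Q_S).
\end{align*}
This vanishes when $\RG(\cB,M)=0$, and equals $j_*\cE_S$ when $M$ is trivial.

Set $\cE'=\pi_*i^*\cE_{S'}$. For arbitrary $M$, apply the vanishing to the cone of $\RG(\cB,M)\to M$. We find that the counit $\pi^*\cE'\to i^*\cE_{S'}$ becomes an isomorphism under $\pi_*(M\ot-)$. These functors are jointly conservative, so
\[
i^*\cE_{S'}\simeq\pi^*\cE',\qquad j_*\cE'\simeq j_*\cE_S .
\]

Using \eqref{eq:kos} for $i$ and the smoothness of $\pi$, we get
\[
\inf\RG_{z'}(\cE_{S'})-\dim N=\inf\RG_z(\cE')+\dim N=\inf\RG_z(\cE_S)+\dim N .
\]
This is the first assertion. Next, $z'$ is good if and only if the completion of $\cE'$ at $z$ is free of rank one. Since $R_S$ is classical, this condition can be read off from $j_*\cE'$. So it holds for $\cE'$ if and only if it holds for $\cE_S$.
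\end{proof}

Together with Theorem \ref{th:unram}, this gives:

\begin{cor}\label{c:anchor}
Unramified points of $R_S$ are good.
\end{cor}

\section{Averaging functors}\label{s:av}

From now on $S$ is nonempty. The sheaf $W_S$ has infinite-dimensional stalks. In this section we construct perfect complexes whose action on $W_S$ produces constructible sheaves.

\subsection{Symbols}

\sss{The functors $\Theta$}
Let $\tau$ be a local system on $U$ with unipotent monodromy along $S$. Set
\[
A_{V,\tau}(F)=\pr_!(H_V(F)\ot\tau),\qquad \pr:\Bun_S\times U\to\Bun_S .
\]
The $n$th iterate is an integral over $U^n$, so the symmetric group acts on it. For a partition $\kappa$ of $n$, let $A^\kappa_{V,\tau}$ be the corresponding Schur functor.

An \emph{averaging functor} $\Theta$ is a finite composition of functors $A^\kappa_{V,\tau}$. Its right adjoint $\Theta^R$ is built in the same way from $A^R_{V,\tau}=\pr_*(H_{V^*}(-)\ot\tau^*)[2]$. Both preserve constructible sheaves. By Theorem \ref{th:action}(1), $\Theta$ acts on $\cA_S$ by the perfect complex
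\[
\cK_\Theta=\bigotimes\mathbb{S}^\kappa\,\RG_c(U,\cV\ot\tau),
\]
which we call its \emph{symbol}. The adjoint $\Theta^R$ acts by $\cK_\Theta^\vee$.

\begin{lemma}\label{l:exist}
For each type $\frt$ occurring in $\Loc_S$, there is an averaging functor whose symbol has support exactly $\Loc_\frt$. If $\frt$ is the type of $\sigma$ and every $V_{j,\sigma}$ is irreducible, we may take
\[
\Theta_\sigma=\prod_jA^{(n)}_{V_j^*,V_{j,\sigma}},
\]
with $n$ large and independent of $\sigma$.
\end{lemma}

\begin{proof}
The complex $\RG_c(U,V^*_{\sigma'}\ot\tau)$ has even cohomology of dimension $\dim\Hom(\tau,V_{\sigma'})$. The dimension of its odd cohomology is bounded independently of $\sigma'$. Let $\kappa$ have $m$ rows of length $n$. Then $\mathbb{S}^\kappa$ is nonzero on a super vector space of dimension $(a|b)$ exactly when $a\ge m$ or $b\ge n$. So for large $n$, the symbol of $A^\kappa_{V^*,\tau}$ has support
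\[
\{\sigma':\dim\Hom(\tau,V_{\sigma'})\ge m\}.
\]
This proves the second assertion.

For the first, let $\mathfrak{a}\subset\CC[\pi_1(U)]$ be the annihilator of $\frt_j$. The algebra $\CC[\pi_1(U)]/\mathfrak{a}^{\dim V_j}$ is finite-dimensional. Given a simple constituent of $\frt_j$ of multiplicity $m$, let $\tau$ be its projective cover over this algebra. Then $\dim\Hom(\tau,V_{j,\sigma'})$ is at most the multiplicity of that constituent in $V_{j,\sigma'}$, with equality when $\sigma'$ has type $\frt$. Now compose the resulting functors, over all $j$ and all constituents.
\end{proof}

\sss{De Rham symbols}\label{sss:dRsymbol}
On $\cD_S$, the functor $A^R_{V,\tau}$ acts by $\RG_{\dR}(U,\cV^*\ot\tau^*)[2]$. The residues are nilpotent, so this is computed by the logarithmic de Rham complex on $X$. In particular it is a perfect complex on $\Conn_S$.

Thus $\Theta^R$ acts on $\cD_S$ by the dual of a perfect complex $\cK_\Theta^{\dR}$, whose fibers agree with those of $\cK_\Theta$. By adjunction, $\Theta(K)\simeq\cK_\Theta^{\dR}\star K$ for every holonomic $K$.

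\subsection{Averaging produces nilpotent sheaves}

Let $\cD_\frt\subset\cD_S$ be the subcategory generated by the objects $\cG\star F$ with $\cG$ supported on $\Conn_\frt$. Define $\cA_\frt\subset\cA_S$ likewise.

\begin{prop}\label{p:key}
Objects of $\cD_\frt$ have nilpotent singular support. If $\cK_\Theta$ is supported on $\Loc_\frt$ and $K$ is any constructible sheaf on $\Bun_S$, then $\Theta(K)$ and $\Theta^R(K)$ are nilpotent, and
\[
\Theta(K)\simeq\cK_\Theta\star\Pi K,\qquad\Theta^R(K)\simeq\cK^\vee_\Theta\star\Pi K .
\]
\end{prop}

\begin{proof}
Let $F\in\cD_\frt$. By \S\ref{sss:types}, $H_V(F)$ lies in the subcategory generated by external products of D-modules on $\Bun_S$ with local systems on $U$. Lemma \ref{l:lisse} then shows that $F$ has nilpotent singular support. By \S\ref{sss:dRsymbol} and Riemann--Hilbert, this applies to $\Theta(K)$ and $\Theta^R(K)$.

It remains to see that $\Theta$ and $\Theta^R$ commute with $\Pi$. They are summands of compositions of functors $A_{V,\tau}$ and $A^R_{V,\tau}$, which preserve $\cA_S$. So we need only check that these preserve the left orthogonal of $\cA_S$. For $A_{V,\tau}$ this follows by adjunction. The cone of $A_{V^*,\tau^*}[2]\to A^R_{V,\tau}$ is computed by nearby cycles along $S$. It is therefore a finite extension of shifts of the functors $Z_{V^*}\star-$, which have the property by \S\ref{sss:Pi}.
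\end{proof}

\begin{cor}\label{c:bounded}
For every closed point $z\in R_S$, we have $\dep(z)>-\infty$.
\end{cor}

\begin{proof}
Choose $\Theta$ as in Lemma \ref{l:exist} for the type of $z$. Up to a shift, $P_S$ is the $!$-pushforward of a holonomic module along an affine map, so it is bounded below. Hecke functors have finite perverse amplitude. Hence
\[
(\cK_\Theta(\lambda))\star W_S\simeq\cO(\lambda)\star\Theta(P_S)
\]
is bounded below for each $\lambda$. By \eqref{eq:exact} and \eqref{eq:E}, so is $\RG(R_S,\cK_\Theta\ot\cE_S(\lambda))$. Beilinson's resolution for a projective embedding of $R_S$ involves only finitely many $\lambda$. It shows that $\cK_\Theta\ot\cE_S$ is bounded below.

Over the local ring at $z$, the complex $\cK_\Theta$ is nonzero. By the Hopkins--Neeman theorem \cite{Nee}, the Koszul complex of the maximal ideal lies in the thick subcategory that it generates. So the tensor product of this Koszul complex with $\cE_S$ is bounded below. Now apply \eqref{eq:kos} to $\RG_z(\cE_S)$.
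\end{proof}

\section{Zariski dense local systems}\label{s:dense}

In this section we show that $\cI_S$ vanishes near every dense point. We prove first that $\cE_S$ is perfect there, and then that it is flat.

\subsection{Finiteness}

Let $R_S^\circ\subset R_S$ be the open subset where every $V_{j,\sigma}$ is irreducible. It contains all dense points. A local system in $R_S^\circ$ has finite automorphism group and no reduction to a proper parabolic subgroup. Consequently $R_S^\circ$ is smooth, and its points are stable for the action of $\vG$.

\begin{prop}\label{p:perfect}
The restriction of $\cE_S$ to $R_S^\circ$ is perfect.
\end{prop}

\begin{proof}
Let $\Sigma\subset R_S^\circ$ be an affine open subset. The functors $\Theta_\sigma$ form a family $\Theta_\Sigma$, with symbol $\cK\in\Perf(\Loc_S\times\Sigma)$.

The sheaf $\Theta_\Sigma(P_S)$ is a constructible sheaf of $\cO(\Sigma)$-modules with perfect stalks. Its microstalks are perfect and commute with base change. At covectors outside $\cN$ they vanish at all closed points of $\Sigma$, by Proposition \ref{p:key}. Thus $\Theta_\Sigma(P_S)$ is nilpotent, and as before it is isomorphic to $\cK\star W_S$.

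The bundles $\cV_x\ot\cO(\lambda)$ generate $\Perf(\Loc_S\times\Sigma)$ and act by constructible kernels. So $(\cG\ot\cK)\star W_S$ has perfect microstalks for every perfect $\cG$. By \eqref{eq:E}, the pushforward of $\cG\ot\cK\ot\cE_S$ to $\Sigma$ is perfect.

The graph $\gamma:\Sigma\to\Loc_S\times\Sigma$ is finite by stability, and it lands in the smooth locus. We may therefore take $\cG=\gamma_*\cO$, and find that $\gamma^*\cK\ot\cE_S|_\Sigma$ is perfect. Since $\gamma^*\cK$ has full support, it generates $\Perf(\Sigma)$ as a thick subcategory \cite{Nee}. Hence $\cE_S|_\Sigma$ is perfect.
\end{proof}

\subsection{Cuspidality}

\sss{Setup}\label{sss:F}
Fix a dense $\sigma$. It is the only $\vG$-local system of its type. Indeed, an element of $\prod\mathrm{GL}(V_j)$ conjugating $\sigma$ into $\vG$ must normalize $\vG$. The resulting automorphism fixes the highest weights of the $V_j$, so it is inner.

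Until the end of this section, $F$ denotes a sheaf of the form
\[
F=\cG\star W_S\simeq(\cV_x\ot\cO(\lambda))\star\Theta_\sigma(P_S),
\qquad\cG=\cK_{\Theta_\sigma}\ot\cV_x\ot\cO(\lambda).
\]
It is constructible, and its stalks vanish outside a quasi-compact open substack.

Fix a maximal parabolic subgroup of $G'$, and Bruhat positions for the flags relative to it. The stack of parabolic torsors with flags in these positions maps to $\Bun_S$, and to the stack of Levi torsors with flags. The constant term $\CT$ is $*$-pullback along the first map followed by $!$-pushforward along the second. We write $\CT^d$ for its part of degree $d\in\mathbb{Z}$, where large $d$ means very unstable.

\begin{lemma}\label{l:cusp}
All constant terms of $F$ vanish.
\end{lemma}

\begin{proof}
Let $\mathfrak{g}^\vee$ be the adjoint representation. The automorphism group of $\sigma$ is the center of $\vG$, so the bundle attached to $\mathfrak{g}^\vee$ is trivial on the formal neighborhood of $\sigma$ in $\Loc_{\vG}(U)$. Hence $H_{\mathfrak{g}^\vee,x}(F)$ is a direct sum of copies of $F$.

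By quasi-compactness, $\CT^d(F)=0$ for large $d$. Suppose $d$ is maximal with $\CT^d(F)\ne0$. Let $\mathfrak{g}^\vee=\bigoplus_{|a|\le m}\mathfrak{g}^\vee_a$ be the grading defined by the parabolic, with $m>0$ and $\mathfrak{g}^\vee_m\neq0$. Geometric Satake is compatible with restriction to the Levi \cite{BG}. So $\CT^{d+m}(H_{\mathfrak{g}^\vee,x}F)$ has a filtration whose pieces are shifts of $H_{\mathfrak{g}^\vee_a,x}\CT^{d+m-a}(F)$.

Only the piece $a=m$ survives. It is nonzero, since the identity functor is a summand of $H_{M^*,x}H_{M,x}$ for any nonzero representation $M$. This contradicts $\CT^{d+m}(F)=0$.
\end{proof}

\subsection{Duality}

\begin{lemma}\label{l:clean}
The map $\RG_c(\Bun_S,F\ot p_!e)\to\RG_c(\Bun_S,F\ot p_*e)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\overline Y$ classify points of $\Bun_S$ with a generalized $N'$-reduction, given by Pl\"ucker data as in \cite{BG}. It contains $Y$ as an open substack, and $\overline p:\overline Y/T\to\Bun_S$ is proper. Let $k:Y\to\overline Y/T$ be the natural map, and $C$ the cone of $k_!e\to k_*e$. We must show that $\overline p^*F\ot C$ has no compactly supported cohomology.

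Stratify $\overline Y/T$ by the shape of the defect and the positions of the flags. Only finitely many strata contribute. By base change, it is enough to prove the vanishing on each substack $Y_{D,w}\subset\overline Y$ with fixed defect divisor $D$ and fixed positions $w$. This is the stack of torsors for a unipotent group scheme, whose simple root bundles are subsheaves $L_\alpha$ of the sheaf of rational $1$-forms.

Call a complex on $Y_{D,w}$ \emph{degenerate} if, for some simple root $\alpha$, it is pulled back from $\prod_{\beta\neq\alpha}H^1(X,L_\beta)$. Such a complex is constant along the fibers of the map to the Levi quotient of the maximal parabolic attached to $\alpha$. The integral of $F$ over one of these fibers is a stalk of a constant term, so it vanishes by Lemma \ref{l:cusp}. It thus suffices to show that $C$ restricts to a finite extension of degenerate complexes.

On $Y$ itself, $C$ is pulled back from the analogous cone on $\bA^n/T$, where $\bA^n=\prod_\alpha H^1(X,\omega)$. The Fourier transform of that cone compares the $!$ and $*$ extensions from the open $T$-orbit. It is a finite extension of complexes, each supported on one coordinate hyperplane. Their inverse transforms are degenerate.

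For the other strata we argue as in \cite[\S6.2]{FGV1}. Choose $v\in U$ away from $D$. Consider the open substack of $\overline Y$ with no defect at $v$, and add a trivialization on the formal disc at $v$. The loop group of $N'$ at $v$ then acts by regluing. The kernel $N^0$ of the residue map from this group to $\bA^n$ preserves $e$ and is normalized by $T$. By smooth base change, $C$ is $N^0$-equivariant. The full loop group acts transitively over $Y_{D,w}$. So the restriction of $C$ is pulled back from the space of $N^0$-orbits, which is
\[
\prod_\beta H^1(X,L_\beta+\omega).
\]
The factor indexed by $\alpha$ vanishes if $L_\alpha\not\subset\omega$.

It remains to find such an $\alpha$. We have $L_\alpha=\omega(\langle\alpha,D\rangle+S_\alpha)$, where $S_\alpha\subset S$ is the set of points at which the root subgroup of $\alpha$ fixes the $T$-fixed flag in position $w$. Suppose $D$ has a nonzero coefficient $\mu$. Then $\mu$ is a nonnegative rational combination of simple coroots, so $\langle\alpha,\mu\rangle>0$ for some $\alpha$. If $D=0$, some flag is not opposite to the reduction, so some $S_\alpha$ is nonempty.
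\end{proof}

\begin{prop}\label{p:dual}
There is an integer $n$, depending only on $(G,X,S)$, such that for all $\sigma$ and $\cG$ as in \S\ref{sss:F},
\[
\RG(\Loc_S,\cG^\vee\ot\cE_S)\simeq\RG(\Loc_S,\cG\ot\cE_S)^*[n].
\]
\end{prop}

\begin{proof}
The left side is $\Hom(F,W_S)$. By Proposition \ref{p:key}, the functor $\Theta_\sigma^R$ inverts the map $P_S\to W_S$. By adjunction, the left side is therefore $\Hom(F,P_S)$.

The group $T$ carries $e$ to its dual, so the Verdier dual $\mathbb{D}P_S$ is a shift of $p_*e$. Up to shifts independent of $F$, we obtain
\[
\Hom(F,P_S)\simeq\RG_c(F\ot p_*e)^*\simeq\RG_c(F\ot p_!e)^*\simeq\Hom(P_S,\mathbb{D}F)\simeq\Hom(P_S,F)^* .
\]
The second step is Lemma \ref{l:clean}, and the last is Theorem \ref{th:exact}(1). We conclude by \eqref{eq:E}.
\end{proof}

\subsection{Rank one}

\begin{theorem}\label{th:dense}
The complex $\cI_S$ is supported on a closed subset of $R_S$ of dimension at most $d_S-|S|+2\dim G$.
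\end{theorem}

\begin{proof}
Fix a dense $\sigma$. The points of $\Loc_S$ over it form a product of Springer fibers modulo the center of $\vG$. This is a proper substack of the smooth stack $R_S^\circ/\vG$, on which $\cE_S$ is perfect. Let $t(\sigma)$ be the largest degree in which a fiber of $\cE_S$ at one of these points has cohomology. Define $t^\vee(\sigma)$ in the same way from $\cE_S^\vee$.

Combine Proposition \ref{p:dual} with Serre duality. Up to a fixed shift, the complexes $\cG^\vee\ot\cE_S$ and $\cG^\vee\ot\cE_S^\vee\ot\omega_{\Loc_S}$ have isomorphic global sections. Take $-\lambda$ sufficiently ample, and take $V$ containing all central characters. Then the top degree of global sections is the top degree of the complex. The fibers of $\cK_{\Theta_\sigma}$ do not depend on the flags. Hence
\[
t^\vee(\sigma)=t(\sigma)+n',
\]
with $n'$ independent of $\sigma$.

For a dense unramified $\sigma$, Corollary \ref{c:anchor} gives $t(\sigma)=t^\vee(\sigma)=0$. So $n'=0$. For every dense $\sigma$, Proposition \ref{p:conn} now gives $t^\vee(\sigma)=t(\sigma)\le0$. Thus the fibers of $\cE_S$ at dense points are concentrated in degree zero.

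The open subset of $R_S^\circ$ on which $\cE_S$ is a vector bundle therefore contains all dense points. By Lemma \ref{l:geom}(2) and Corollary \ref{c:anchor}, the rank is one on each irreducible component. So $\cI_S$ vanishes on this open subset. Apply Lemma \ref{l:geom}(3) to its complement.
\end{proof}

\section{Patching}\label{s:patch}

We now let the set of marked points grow, and compare the estimates of the preceding sections.

\subsection{Full faithfulness in the Betti setting}

\begin{theorem}\label{th:betti}
We have $\cI_S=0$. Equivalently, $\Phi:\QC(\Loc_S)\to\cA_S$ is fully faithful.
\end{theorem}

\begin{proof}
By \S\ref{sss:k0}, it suffices to show that every closed point $z\in R_S$ is good. Using Corollary \ref{c:bounded}, choose $m\ge1$ with $\dep(z)\ge-m$. Choose $S'\supset S$ with
\[
|S'|>m+2\dim G .
\]
Lift $z$ to a point $z'\in R_{S'}$ with trivial monodromy along $S'\setminus S$.

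By Proposition \ref{p:level}, the complex $\RG_{z'}(\cE_{S'})$ lies in degrees $\ge d_{S'}-m$. Since $R_{S'}$ is Cohen--Macaulay, $\RG_{z'}(\cO)$ lies in degree $d_{S'}$. So $\RG_{z'}(\cI_{S'})$ lies in degrees $\ge d_{S'}-m$.

On the other hand, $\cI_{S'}$ lies in degrees $\le0$ by Proposition \ref{p:conn}. By Theorem \ref{th:dense}, it is supported on a closed subset of dimension less than $d_{S'}-m$. Grothendieck's vanishing theorem needs no finite generation hypothesis. It shows that $\RG_{z'}(\cI_{S'})$ lies in degrees $<d_{S'}-m$.

Thus $\RG_{z'}(\cI_{S'})=0$, and $z'$ is good. By Proposition \ref{p:level}, so is $z$.
\end{proof}

\section{The essential image}\label{s:image}

The essential image of $\Phi$ is the left orthogonal to $\ker c$. In this section we identify $\ker c$ with the anti-tempered sheaves.

\subsection{Symmetries of the kernel}

By Lemma \ref{l:local}(1) and adjunction, $\ker c$ is stable under Hecke functors along $S$. When $G$ is not adjoint, we need some further symmetries.

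\sss{Adjoint modifications}
Let $h$ be a product of Hecke kernels for $G_{\ad}$ at points $x_i\in X$. Suppose they are supported on the components of coweights $\mu_i$, and that $\sum\mu_i$ is a coweight of $T$. A lift $\ell$ of the $T_{\ad}$-bundle $\cO(\sum\mu_ix_i)$ to a $T$-bundle then lifts $h$ to a functor $h^\ell$ on sheaves on $\Bun_S$. Namely, view a $G$-bundle as a bundle for $(G\times T)/Z(G)$, perform the modification there, and twist back by $\ell$.

If $h$ consists of length zero elements along $S$, then $h^\ell$ is induced by an automorphism of $\Bun_S$. We call these automorphisms \emph{rotations}. They include the translations by $Z(G)$-torsors.

\begin{lemma}\label{l:rot}
Rotations preserve $\ker c$.
\end{lemma}

\begin{proof}
Let $F\in\ker c$. First let $h$ consist of Satake kernels for representations $M_i$ of the simply connected cover of $\vG$. The singular support estimate of \cite{NY-spec} is \'etale local. It shows that $h^\ell(F)$ is locally constant in the pair $((x_i),\ell)$.

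Moving $x_i$ around a loop $\gamma$ changes $\ell$ by the $Z(G)$-torsor Poincar\'e dual to $\gamma\ot\mu_i$. So the space of pairs is connected, provided the $\mu_i$ generate the coweights of $T_{\ad}$ modulo those of $T$. In that case we can move all the $x_i$ to $x$ and reach the canonical lift. This gives $h^\ell(F)\simeq H_{\ot M_i,x}(F)\in\ker c$.

In general, adding pairs of kernels $M,M^*$ at $x$ replaces $h^\ell(F)$ by a sheaf containing it as a summand. So $h^\ell(F)\in\ker c$ for all Satake kernels. By nearby cycles, the same holds for central sheaves along $S$.

Finally, a length zero kernel $h_s$ is a summand of $(h_s\star Z_{M_s^*})\star Z_{M_s}$. If $M_s$ has the appropriate central character, the first factor is a Hecke kernel for $G$.
\end{proof}

Let $\Lambda\subset\cN$ be the union of the singular supports of all objects of $\ker c$. By Theorem \ref{th:exact}(1), we have $\xi_S\notin\Lambda$.

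\begin{lemma}\label{l:sat}
Let $\xi,\xi'\in\cN$ be nonzero covectors whose adjoint Higgs bundles are isomorphic over $U$. If $\xi\in\Lambda$, then $\xi'\in\Lambda$.
\end{lemma}

\begin{proof}
We connect the two points by lines, as in \cite[\S4]{KL}. At each $s$ they define Iwahori subalgebras $\mathfrak{i}$ and $\mathfrak{i}'$, both annihilated by the Higgs field. Every Iwahori subalgebra on a minimal gallery between them lies in $\mathfrak{i}+\mathfrak{i}'$, so it is also annihilated. After following these galleries, we reach a point that differs from $\xi'$ by a rotation.

By Lemma \ref{l:rot}, it remains to treat one step of a gallery. There $\xi$ and $\xi'$ are pullbacks of a single covector $\eta$ along a $\mathbb{P}^1$-bundle $\pi$, given by a minimal parahoric. Suppose $\xi\in\ssupp(F)$ with $F\in\ker c$. The line of pullbacks of $\eta$ either lies in $\ssupp(F)$ or meets it in a nonempty finite set. In the second case, Lemma \ref{l:isolated} gives $\eta\in\ssupp(\pi_*F)$. The whole line then lies in the singular support of $\pi^*\pi_*F\in\ker c$.
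\end{proof}

\subsection{Non-vanishing of Whittaker coefficients}

\begin{theorem}\label{th:image}
For $F\in\cA_S$, the following are equivalent:
\begin{enumerate}
\item $c(F)=0$;
\item no Higgs field in $\ssupp(F)$ is regular at the generic point of $X$;
\item $F$ is anti-tempered.
\end{enumerate}
Consequently the essential image of $\Phi$ is $\cA_S^{\mathrm{temp}}$.
\end{theorem}

\begin{proof}
Hecke functors preserve (2), because Hecke correspondences do not change the Higgs field generically. So (2) implies (3) by Theorem \ref{th:exact}(2). Condition (3) is preserved by the action of $\cV_x\ot\cO(\lambda)$, and it forces the microstalk at $\xi_S$ to vanish. So (3) implies (1).

To prove that (1) implies (2), we describe the generically regular locus for $G_{\ad}$, following \cite[\S2.10]{BD}. A generically regular nilpotent Higgs field $\varphi$ determines a $B$-reduction. Fix its degree and the positions of the flags relative to it. The resulting stratum maps to a product of symmetric powers of $X$, by taking the zeros of the simple root components $\varphi_\alpha$. This map has a section, given by $T$-bundles with the Higgs field $\sum\varphi_\alpha$.

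Filtering by height presents the map as a tower. Each step is governed by a complex of vector bundles that is generically $\ad(\sum\varphi_\alpha):\mathfrak{n}_j\to\mathfrak{n}_{j+1}\ot\omega$, for some $j\ge1$. This map is generically surjective, so the complex has no second hypercohomology. Each step is therefore smooth and surjective with connected fibers. In particular the stratum is irreducible.

Suppose $F\in\ker c$ violates (2). Its singular support is a union of irreducible components of $\cN$, so its image in the adjoint nilpotent cone contains a whole stratum. Take the point of the section at which all zeros lie in $S$. Over $U$, this Higgs bundle is isomorphic to that of $\xi_S$. Lemma \ref{l:sat} gives $\xi_S\in\Lambda$, a contradiction.
\end{proof}

\section{The de Rham equivalence}\label{s:dR}

In this section we transfer the Betti results to D-modules, one type at a time.

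\subsection{Riemann--Hilbert for a fixed type}

Fix a type $\frt$, and choose $\Theta$ as in Lemma \ref{l:exist}. Write $\cK$ and $\cK^{\dR}$ for its two symbols.

\begin{prop}\label{p:RH}
The Riemann--Hilbert correspondence induces an equivalence $\cA_\frt\simeq\cD_\frt$. It is compatible with Hecke functors and with $\Hom(P_S,-)$. Under the identification of formal completions in \S\ref{sss:types}, there are natural isomorphisms
\[
H^n(c^{\dR}F)\simeq H^n(cF),\qquad F\in\cA_\frt .
\]
\end{prop}

\begin{proof}
For a $\CC$-point $E$ of $\Bun_S$, let $\delta_E$ be the $!$-pushforward of $\CC$. The $!$-fiber at $E$ is continuous on both $\cD_S$ and $\cA_S$. So the constructible sheaf $\Theta(\delta_E)$ defines compact objects $\cK^{\dR}\star\delta_E\in\cD_\frt$ and $\cK\star\Pi\delta_E\in\cA_\frt$.

These objects generate in both cases. If $F$ is right orthogonal to them, then $\Theta^RF$ has zero $!$-fibers. It has nilpotent singular support by Proposition \ref{p:key}, so it is zero. Then $F=0$, because the symbol has full support on the locus of type $\frt$.

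Riemann--Hilbert identifies the morphisms between these generators, which gives the equivalence. The compatibilities hold on compact objects, and extend by continuity.

The sheaf $H^n(cF)$ on $R_S$ is associated to the $\vG$-equivariant graded module
\[
\bigoplus_{V,\lambda}V^*\ot H^n\Hom\big(P_S,\ \cO(\lambda)\star H_{V,x}F\big)
\]
over the homogeneous coordinate ring. Here $V$ runs through the irreducible representations. The sheaf $H^n(c^{\dR}F)$ is supported on the same formal completion and has the same description.

The ring is generated by the matrix coefficients of the monodromy and the Pl\"ucker coordinates of the flags. By Theorem \ref{th:action}, in both settings the former act by parallel transport in $H_V(F)$. The latter act by parallel transport to the nearby cycles at $s$, followed by the highest weight map from $Z_V$ to a Wakimoto sheaf. Riemann--Hilbert preserves these operations, so the two modules agree.
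\end{proof}

\subsection{End of the proof}

\begin{theorem}\label{th:dR}
The functor $\Phi^{\dR}:\QC(\Conn_S)\to\cD_S$ is fully faithful, with essential image $\cD_S^{\mathrm{temp}}$.
\end{theorem}

\begin{proof}
Fix $\frt$, and consider $\Psi=c^{\dR}\circ\Phi$ on complexes supported on $\Loc_\frt$. By Theorem \ref{th:betti} and Proposition \ref{p:RH}, this functor is $t$-exact and is an equivalence on hearts. The two spectral stacks are classical. So their bounded coherent complexes with the given supports form the bounded derived categories of the coherent hearts. Hence $\Psi$ is an equivalence between these two categories.

We have $\Phi(\cK)\simeq\Theta(P_S)\simeq\Phi^{\dR}(\cK^{\dR})$. For a coherent complex $\cG$ supported on $\Loc_\frt$, this gives
\[
\Hom(\cK,\cG)\simeq\Hom(\Phi\cK,\Phi\cG)\simeq\Hom(\cK^{\dR},\Psi\cG).
\]
The identity of $\cK$ corresponds to the unit map
\[
\cK^{\dR}\longrightarrow\Psi\cK\simeq\cK^{\dR}\ot\cE^{\dR}_S .
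\]
Since $\Psi$ is an equivalence, this map is an isomorphism by Yoneda's lemma. So $\cO\to\cE_S^{\dR}$ is an isomorphism on the fiber at every $\CC$-point of $\Conn_\frt$. Letting $\frt$ vary and applying \S\ref{sss:k0}, we conclude that $\Phi^{\dR}$ is fully faithful.

It remains to show that $c^{\dR}(F)=0$ if and only if $F$ is anti-tempered. Both conditions can be tested after restriction of scalars, so we may assume that $F$ is defined over $k_0$. The functors $\Theta^R$ commute with Hecke functors and averaging at $s$. By \S\ref{sss:k0}, each condition therefore holds for $F$ if and only if it holds for $\Theta^RF\in\cD_\frt$ for every type $\frt$. On $\cD_\frt$ the two conditions agree, by Proposition \ref{p:RH} and Theorem \ref{th:image}.
\end{proof}

\appendix

\section{Lower bounds on singular support}

We record two facts used in \S\ref{s:av} and \S\ref{s:image}. Both come from \cite[\S20]{AGKRRV}. We include the arguments because we need the first for sheaves with infinite-dimensional stalks, and the second with level structure.

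\subsection{Isolated covectors}

\begin{lemma}\label{l:isolated}
Let $f:Y_1\to Y_2$ be a proper schematic map, with $Y_2$ smooth and $Y_1$ smooth near a point $y$. Let $F$ be a D-module on $Y_1$, or a sheaf whose singular support lies in a conic algebraic Lagrangian. Let $\eta\ne0$ be a covector at $f(y)$. If $y$ is an isolated point of
\[
\{y'\in f^{-1}(f(y)):\ df_{y'}(\eta)\in\ssupp(F)\},
\]
then $\eta\in\ssupp(f_*F)$.
\end{lemma}

\begin{proof}
For D-modules this is \cite[Theorem 20.1.3]{AGKRRV}. For sheaves, we may assume that $Y_1$ and $Y_2$ are schemes. The germ of $(df)^{-1}\ssupp(F)$ at $(y,\eta)$ has dimension at least $\dim Y_2$. It is finite over $T^*Y_2$ with isotropic image, so this image is Lagrangian.

Singular support is closed, so we may replace $\eta$ by a general point of the image. Choose a holomorphic function $u$ such that the graph of $du$ meets the image transversely at $\eta$. Then the graph of $d(u\circ f)$ meets $\ssupp(F)$ in an isolated point over $y$.

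The vanishing cycles of $F$ there are nonzero. Indeed, by $t$-exactness we may assume that $F$ is perverse. A Morse perturbation then filters the vanishing cycles by microstalks, which occur with positive intersection multiplicities. By proper base change, these vanishing cycles form a summand of the vanishing cycles of $f_*F$ along $u$.
\end{proof}

\subsection{Hecke transforms that are lisse along the curve}

\begin{lemma}\label{l:lisse}
Let $F\in\cD_S$. Suppose that for every $V$, all covectors in $\ssupp(H_V(F))$ have zero component in $T^*U$. Then $\ssupp(F)\subset\cN$.
\end{lemma}

\begin{proof}
Suppose $(E,\varphi)\in\ssupp(F)$, and that $\varphi(v)$ is not nilpotent for some $v\in U$. Let $M$ be the centralizer of its semisimple part. On the formal disc at $v$, we can reduce $(E,\varphi)$ to $M$, in such a way that $\ad(\varphi)$ is invertible on $\mathfrak{g}/\mathfrak{m}$.

Choose a central coweight $\lambda$ of $M$, with centralizer $M$, such that $\langle\lambda,\varphi(v)\rangle\ne0$. Let $E'$ be the modification of $E$ by $\lambda$ at $v$. On the open stratum of the corresponding Hecke stack, the pullback of $\varphi$ agrees with the pullback of the covector
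\[
\eta=(\varphi,\pm\langle\lambda,\varphi(v)\rangle)\in T^*_{(E',v)}(\Bun_S\times U).
\]

At any nearby point of the fiber over $(E',v)$ where $\eta$ is characteristic, $\varphi$ must remain holomorphic at $v$. By the invertibility of $\ad(\varphi)$, such a modification lies in $\Gr_M$. The Schubert variety meets the relevant component of $\Gr_M$ in a single point. So Lemma \ref{l:isolated} applies, and $\eta$ lies in the singular support of a Hecke transform of $F$. This contradicts the hypothesis.
\end{proof}

\end{document}
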